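\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\B{\mathcal B}\def\J{\mathcal J}\def\grS{\mathfrak S}
\def\x{\mathbf x}\def\y{\mathbf y}\def\z{\mathbf z}\def\h{\mathbf h}
\def\bft{\mathbf t}\def\bfv{\mathbf v}
\def\eps{\varepsilon}\def\d{\,\mathrm d}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\meas}{meas}

\begin{document}
\title[Higher order expansions and Weyl's inequality]{Higher order expansions on hypersurfaces and Weyl's inequality for forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an integral form of degree $d$ whose singular locus has codimension $r$. Schindler expanded the number of solutions of $F(\x)=n$ in a large box to $K$ orders, for $r$ of size $d2^dK^2$. We prove the expansion for $r>(2^d-2)(K+1)$ in every degree, and for $r>2^{d-1}(K+3)-4$ in all large degrees. Linear growth in $K$ is necessary, and for quadratic forms our condition is best possible for every $K$. For the second condition we show that Weyl's inequality holds for every form of large degree with the exponent $r/2^{d-1}$.
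\end{abstract}
\maketitle

\section{Introduction}
Let $F\in\Z[x_1,\ldots,x_s]$ be a form of degree $d\ge2$, and let $\B=\prod_{i=1}^s(a_i,b_i]$ be a box. We write $R_\B(P,n)$ for the number of $\x\in\Z^s\cap P\B$ with $F(\x)=n$, and $\sigma$ for the dimension of the affine variety $\nabla F=0$. Birch \cite{Bir} determined the leading term of $R_\B(P,n)$ when $s-\sigma>(d-1)2^d$. For $n=0$ and a smoothly weighted count, this assumption was relaxed by Browning and Prendiville \cite{BP}, and recently by Diao and Wurzinger \cite{DW}, whose threshold is $(d-\sqrt d+O(1))2^d$.

The boundary of the box produces further terms. In Waring's problem their effect was noticed by Loh \cite{Loh}, and they were computed by Vaughan and Wooley \cite{VW}. For general forms Schindler \cite[Theorem 1.1]{Sch} obtained the terms of orders $P^{s-d},\ldots,P^{s-d-K+1}$ under the condition
\begin{equation}\label{old}
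s-\sigma>(d-1)2^{d-1}(2K^2+2K-2).
\end{equation}
We know of no later improvement for $K\ge2$. This paper is about the true dependence on $K$.

We first recall the terms of Schindler's expansion. They are indexed by triples $\iota=(I_1,I_2,\tau)$, where $I_1,I_2\subset\{1,\ldots,s\}$ are disjoint and $\tau\in\Z_{\ge0}^s$ is supported on $I_1\cup I_2$. Let $I_3$ be the set of remaining indices and put $|\iota|=|I_1|+|I_2|+|\tau|$. With $\beta_l(x)=B_l(\{x\})$ the periodic Bernoulli functions, set
\begin{align*}
S_\iota(P;a,q)=\sum_{0\le\z<q}e\Big(\frac aqF(\z)\Big)&\prod_{i\in I_1}\frac{(-1)^{\tau_i+1}}{(\tau_i+1)!}\beta_{\tau_i+1}\Big(\frac{Pb_i-z_i}q\Big)\\
\times&\prod_{i\in I_2}\frac{(-1)^{\tau_i}}{(\tau_i+1)!}\beta_{\tau_i+1}\Big(\frac{Pa_i-z_i}q\Big).
\end{align*}
Let $J_\iota(\gamma)$ be the integral of $\partial_\x^\tau e(\gamma F(\x))$ over the face of $\overline\B$ on which $x_i=b_i$ for $i\in I_1$ and $x_i=a_i$ for $i\in I_2$. The singular series and singular integrals are
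\begin{gather*}
\grS_\iota(P,n)=\sum_{q=1}^\infty\sum_{\substack{a=1\\(a,q)=1}}^qq^{|\iota|-s}S_\iota(P;a,q)e(-an/q),\\
\J_\iota(t)=\int_\R J_\iota(\gamma)e(-\gamma t)\d\gamma .
\end{gather*}

Throughout, $d_0$ is a sufficiently large absolute constant, and
\[
w=\begin{cases}2^d-2&\text{if }2\le d<d_0,\\ 2^{d-1}&\text{if }d\ge d_0,\end{cases}
\qquad\qquad\Theta=\frac{s-\sigma-2^{d+1}+4}{w}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge2$ and $K\ge1$, and assume that $\Theta>K-1$. This is the case if
\begin{equation}\label{new1}
s-\sigma>(2^d-2)(K+1),
\end{equation}
and also if $d\ge d_0$ and
\begin{equation}\label{new2}
s-\sigma>2^{d-1}(K+3)-4.
\end{equation}
Then for every $\eps>0$, uniformly in $n\in\Z$ and $P\ge1$,
\[
R_\B(P,n)=\sum_{|\iota|<K}\grS_\iota(P,n)\J_\iota(P^{-d}n)P^{s-d-|\iota|}+O\big(P^{s-d-K}+P^{s-d-\Theta+\eps}\big).
\]
The series and integrals in this formula converge absolutely and are bounded.
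\end{theorem}

For example, three orders for a cubic form need $s-\sigma\ge25$, where \eqref{old} asks for $177$. Condition \eqref{new2} has the same slope in $K$ as the condition $s>2^{d-1}(K+1)$ which the inequalities of Weyl and Hua give on the minor arcs in Waring's problem, see \cite[\S1]{VW}. The reason is the next theorem. Put $S(\alpha)=\sum_{\x\in P\B}e(\alpha F(\x))$.

\begin{theorem}\label{weyl}
If $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, then
\[
S(\alpha)\ll P^{s+\eps}\Big(\frac1q+\frac1P+\frac q{P^d}\Big)^{(s-\sigma)/w}.
\]
\end{theorem}

For $d\ge d_0$, every form thus obeys the bound that Weyl's classical inequality gives for diagonal forms. In Birch's method the exponent of $1/q$ is smaller by a factor $d-1$.

In the other direction we prove that \eqref{new1} is best possible for $d=2$, and that in no degree can the hypothesis grow more slowly than linearly in $K$.

\begin{theorem}\label{sharp}
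{\rm(i)} Let $K\ge1$ and $F=x_1y_1+\ldots+x_{K+1}y_{K+1}$, so that $s-\sigma=2K+2$. For some box, a series $\grS_\iota(P,0)$ with $|\iota|=K-1$ diverges. Moreover there is a box with
\[
R_\B(P,0)-\sum_{|\iota|<K-1}\grS_\iota(P,0)\J_\iota(0)P^{s-2-|\iota|}=\Omega\big(P^{s-2-(K-1)}\log P\big).
\]
{\rm(ii)} Let $j\ge2$ be even, $s\le dj+1$, $F=x_1^d+\ldots+x_s^d$ and $\B=(0,1]^s$. Then a series $\grS_\iota(P,1)$ with $|\iota|=j$ diverges.
\end{theorem}

For $d\ge3$ the best slope in $K$ therefore lies between $d$ and $w$. We do not determine it. We also leave open whether the exponent $2^{d-1}$ is valid for $3\le d<d_0$, and we have not computed $d_0$.

Our proofs use the iterated van der Corput differencing of Browning and Heath-Brown \cite{BHB} and Browning and Prendiville \cite{BP}, with each shift multiplied by an integer that depends on $\alpha$. Divisors of the denominator of $\alpha$ play this role in Heath-Brown's $q$-analogue of van der Corput's method, see \cite{HB94}. Our multipliers are mostly unrelated to that denominator. We choose them so as to move $\alpha$ very close to a fraction with a prime denominator of prescribed size, where Deligne's bound applies. When no such choice is available we use a sublevel set estimate, suggested by the pullback formula for transfinite diameters of DeMarco and Rumely \cite{DR}. On the major arcs we follow Schindler's use of the Euler--Maclaurin formula, but with denominators almost as large as $P$.

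As in \cite{Sch}, there is an application to rational points. Let $N_X(P)$ count the rational points of naive height at most $P$ on the projective hypersurface $X$ given by $F=0$. For $\B=(-1,1]^s$ put
\[
\widetilde\grS_\iota(P)=\frac12\sum_{m\ge1}\mu(m)m^{-(s-d-|\iota|)}\grS_\iota(P/m,0).
\]

\begin{theorem}\label{rat}
If $\Theta>K-1$, then for non-integral $P>1$ one has
\[
N_X(P)=\sum_{|\iota|<K}\widetilde\grS_\iota(P)\J_\iota(0)P^{s-d-|\iota|}+O\big(P^{s-d-K}+P^{s-d-\Theta+\eps}\big).
\]
\end{theorem}

Section 2 fixes notation, and Section 3 sets up the differencing. Sections 4 and 5 contain the pointwise bounds, in all degrees and in large degrees respectively. We treat the minor arcs in Section 6, the major arcs in Section 7, and the singular series and integrals in Section 8. Theorems \ref{main}, \ref{weyl} and \ref{rat} are proved in Section 9, and Theorem \ref{sharp} in Section 10.

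\section{Notation and preliminaries}
We put $r=s-\sigma$ and $e(x)=e^{2\pi ix}$. For a real vector, $|\xi|$ is the maximum norm and $\|\xi\|$ the distance to the integer lattice. For a multi-index, $|\kappa|$ is the sum of the entries. Implied constants may depend on $F$, $\B$, $K$, on the arbitrarily small $\eps>0$ and on the arbitrarily large integer $N$. We may always assume that $P$ is large.

A \emph{weight of scale $P$} is a smooth function $W$ on some $\R^\rho$, supported in $|\y|\ll P$, with $\partial^\kappa W\ll_\kappa P^{-|\kappa|}$ for all $\kappa$. By Poisson summation,
\begin{equation}\label{linear}
P^{-\rho}\sum_{\y\in\Z^\rho}W(\y)e(\xi\cdot\y)\ll(1+P\|\xi\|)^{-N}.
\end{equation}
Hence if $\Psi(\y)=\sum_{\bfv\bmod q}c(\bfv)e(\bfv\cdot\y/q)$, then
\begin{equation}\label{periodic}
P^{-\rho}\sum_{\y}W(\y)\Psi(\y)e(\xi\cdot\y)\ll(1+q/P)^\rho\max_\bfv|c(\bfv)|.
\end{equation}
We combine this with Deligne's bound \cite[Th\'eor\`eme 8.4]{Del}: if $f\in\F_p[y_1,\ldots,y_\rho]$ has degree $l$ prime to $p$ and non-singular leading form, then $|\sum_\y e(f(\y)/p)|\le(l-1)^\rho p^{\rho/2}$.

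Fix a smooth compactly supported $\omega\ge0$ which equals $1$ near $\overline\B\cup[0,1]^s$, and define
\[
U(\alpha)=\sup_{\xi\in\R^s}P^{-s}\Big|\sum_\x\omega(\x/P)e(\alpha F(\x)+\xi\cdot\x)\Big|,\qquad Q(\alpha)=\min_{q\ge1}\big(q+P^d\|q\alpha\|\big).
\]
If the minimum is attained at $q$, then $\alpha=a/q+\gamma P^{-d}$ with $(a,q)=1$ and $Q(\alpha)=q(1+|\gamma|)$. The Fourier transform of an interval of $O(P)$ integers has $L^1$-norm $O(\log P)$. So for all $\xi$ and all boxes $\B'$ contained in $\B$ or in $[0,1]^s$,
\begin{equation}\label{box}
\sum_{\x\in P\B'}e(\alpha F(\x)+\xi\cdot\x)\ll P^{s+\eps}U(\alpha).
\end{equation}

Let $\Bbbk$ be $\Q$, or $\F_p$ for a sufficiently large prime $p$. The \emph{rank} $\rk G$ over $\Bbbk$ of a form $G$ in $s$ variables is the codimension of $\nabla G=0$ over $\overline\Bbbk$. We give non-zero linear forms the rank $s$. Thus $\rk F=r$.

\begin{lemma}\label{geom}
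Let $G$ be an integral form of degree $2\le l\le d$ and of rank $\rho$ over $\Bbbk$. With constants independent of $G$ and $\Bbbk$, the following hold.

{\rm(i)} Let $H\ge1$, with $H\ll p$ if $\Bbbk=\F_p$. There are $O(H^{s-\rho+j})$ integer vectors $|\h|\le H$ with $\rk(\h\cdot\nabla G)\le j$.

{\rm(ii)} If $\rho\ge1$, there is an integral $s\times\rho$ matrix $A$ with entries $O(1)$ such that $G(A\y)$ is non-singular over $\Bbbk$.
\end{lemma}

\begin{proof}
For $l=2$ part (i) is linear algebra. In general, by \cite[Lemma 2.4]{BP} the vectors lie on a variety over $\Bbbk$ of dimension at most $s-\rho+j$, defined by $O(1)$ equations of degree $O(1)$. Such a variety has $O(H^{s-\rho+j})$ points in our box, see \cite[Lemma 2.5]{BP}.

A generic $\mathbb P^{\rho-1}$ misses the singular locus of the projective hypersurface $G=0$, and by Bertini's theorem it meets the smooth part transversally. So the discriminant of $G(A\y)$ is a non-zero polynomial of bounded degree in $A$. It cannot vanish on a sufficiently large bounded grid, which gives (ii).
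\end{proof}

Let $A$ be such a matrix and $W$ a weight of scale $P$ on $\R^s$. We replace $\x$ by $\x+A\y$ and average over $\y$ against a fixed bump function dilated by $P$. For any function $\Psi$ this gives
\begin{equation}\label{slice}
P^{-s}\sum_\x W(\x)\Psi(\x)\ll P^{-\rho}\Big|\sum_{\y\in\Z^\rho}W'(\y)\Psi(\x_0+A\y)\Big|,
\end{equation}
for some integer vector $|\x_0|\ll P$ and some weight $W'$ of scale $P$.

\section{Differencing with multipliers}
Given $0\le k\le d-1$ and $H\ge1$, we put
\[
H_i=H^{2^i}\quad(0\le i\le k),\qquad\Pi=H_1\cdots H_k=H^{2^{k+1}-2}.
\]
We call $m$ \emph{admissible} if $m=m_1\cdots m_k$ with positive integers $m_i\ll P/H_i$. Start with $F_0=F$ and $\Phi_0(\x)=\omega(\x/P)e(\alpha F(\x)+\xi\cdot\x)$. For integer vectors $|\h_i|\le H_i$ define
\[
F_i=\h_i\cdot\nabla F_{i-1},\qquad\Phi_i(\x)=\Phi_{i-1}(\x+m_i\h_i)\overline{\Phi_{i-1}(\x)},
\]
and write $U_i=P^{-s}|\sum_\x\Phi_i(\x)|$ for $0\le i\le k$.

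\begin{lemma}\label{vdc}
Let $m$ be admissible and $E\ge1$, and assume $H_k\ll p$ if $\Bbbk=\F_p$. If $U_k\ll EH_k^{-\rk F_k}$ for all $\xi,\h_1,\ldots,\h_k$, then $U(\alpha)\ll EH^{-r}$.
\end{lemma}

\begin{proof}
We show $U_i\ll EH_i^{-\rk F_i}$ by downward induction. Let $\rho=\rk F_{i-1}$. Since $m_iH_i\ll P$, van der Corput's inequality and Lemma \ref{geom}(i) give
\[
U_{i-1}^2\ll H_i^{-s}\sum_{|\h_i|\le H_i}U_i\ll EH_i^{-s}\sum_{j=0}^sH_i^{s-\rho+j}H_i^{-j}\ll EH_{i-1}^{-2\rho}.\qedhere
\]
\end{proof}

We have $\Phi_k(\x)=W(\x)e(\alpha mg(\x)+\xi'\cdot\x)$, where $W$ is a weight of scale $P$, where $\xi'=0$ unless $k=0$, and where
\[
g(\x)=\int_{[0,1]^k}F_k(\x+t_1m_1\h_1+\ldots+t_km_k\h_k)\d\bft .
\]
The polynomial $g$ is integral, since the $i$th difference is divisible by $m_i$. Its part of degree $d-k$ is $F_k$, whose coefficients are $O(\Pi)$. If $\rk F_k=0$, the hypothesis of Lemma \ref{vdc} is trivial. If $k\le d-2$ and $\rho=\rk F_k\ge1$, then Lemma \ref{geom}(ii) and \eqref{slice} give
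\begin{equation}\label{final}
U_k\ll P^{-\rho}\Big|\sum_{\y\in\Z^\rho}W(\y)e(\alpha mf(\y)+\xi'\cdot\y)\Big|,
\end{equation}
with new $W$ and $\xi'$ of the same kind. Here $f(\y)=g(\x_0+A\y)$ is integral of degree $d-k$, its leading form is non-singular over $\Bbbk$, and
\begin{equation}\label{deriv}
\partial^\kappa f(\y)\ll\Pi P^{d-k-|\kappa|}\qquad(|\y|\ll P).
\end{equation}
In particular, a factor $e(\theta f)$ with $\theta\ll P^{k-d}/\Pi$ can be absorbed into $W$.

\begin{lemma}\label{prime}
Let $k\le d-2$. Suppose that there are an admissible $m$, a prime $p$ and an integer $b$ with
\[
H_k^2\ll p\ll P^2/H_k^2,\qquad p\nmid b,\qquad|\alpha m-b/p|\ll P^{k-d}/\Pi .
\]
Then $U(\alpha)\ll H^{-r}$.
\end{lemma}

\begin{proof}
If $p$ is bounded, so is $H$. Otherwise take $\Bbbk=\F_p$. In \eqref{final} we may replace $\alpha m$ by $b/p$. Deligne's bound and \eqref{periodic} give $U_k\ll p^{-\rho/2}(1+p/P)^\rho\ll H_k^{-\rho}$, and Lemma \ref{vdc} applies.
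\end{proof}

\section{Weyl's inequality I}
Differencing down to linear polynomials gives a bound in every degree.

\begin{lemma}\label{W1}
One has $U(\alpha)\ll P^\eps\min(P,Q(\alpha))^{-r/(2^d-2)}$.
\end{lemma}

\begin{proof}
Put $R=\min(P,Q(\alpha))$. We may assume $R\ge P^{3\eps}$. Take $k=d-1$ and $\Bbbk=\Q$, define $H$ by $\Pi=RP^{-3\eps}$, and set $X=RP^{-2\eps}$. By Dirichlet's theorem there are coprime $a,q$ with $q\le X$ and $\theta=|q\alpha-a|\le1/X$. Since $q+P^d\theta\ge R$, we have $\theta\ge R/(2P^d)$.

Let $\ell\ll\log P$ be the least prime not dividing $q$. Every power of $\ell$ up to $P^{d-1}/(\Pi\ell^{d-1})$ is admissible, and so is $1$. Let $m$ be the largest of these numbers with $m\theta\le1/X$. Then
\[
m\theta\ge\min\Big(\frac1{\ell X},\frac{\theta P^{d-1}}{\Pi\ell^d}\Big)\ge P^{\eps-1}.
\]
If $F_k\ne0$, it has a coefficient $c$ with $0<|c|\le X/2$. The number $\alpha mc$ differs from $amc/q$ by $m\theta|c|/q\le1/(2q)$. So $\|\alpha mc\|\ge1/(2q)$ if $q\nmid c$, and $\|\alpha mc\|\ge m\theta$ if $q\mid c$. In both cases $\|\alpha mc\|\ge P^{\eps-1}$, and \eqref{linear} gives $U_k\ll P^{-s}\le H_k^{-s}$. Now apply Lemma \ref{vdc}.
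\end{proof}

\section{Weyl's inequality II}
In this section $d\ge d_0$, and we put
\[
\eta=2^{1-d},\qquad H=P^\eta,\qquad D=P^{2-2\eta}.
\]
We show that $U(\alpha)\ll P^\eps H^{-r}$ whenever $Q(\alpha)\ge P^{1/2}$. The ranges $Q(\alpha)\le2D$ and $Q(\alpha)>2D$ need different arguments. For the first we use the following estimate, in which the exponent is proportional to the number of variables.

\begin{lemma}\label{sub}
Let $\phi=(\phi_1,\ldots,\phi_\rho)$ be real polynomials of degree $l\ge1$ in $\rho$ variables. Assume that their leading forms have integer coefficients of size at most $B$ and no common complex zero other than $0$.

{\rm(i)} If $\phi$ is integral and $u\ge B$ is an integer, the $\y\in\Z^\rho$ with $\phi(\y)\equiv0\bmod u$ have density $O(u^\eps(B/u)^{\rho/(2l)})$.

{\rm(ii)} For $0<\delta\le1$, the $\y\in[-C,C]^\rho$ with $|\phi(\y)|\le\delta$ have volume $O(\delta^{\rho/(2l)-\eps})$.

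The constants depend only on $\rho,l,C,\eps$.
\end{lemma}

\begin{proof}
Let $Z$ be the set in question and $\mu>0$ its density in $\Z^\rho$ or $[-C,C]^\rho$. Put $L=2l(\rho+1)$, and let $M$ be the number of multi-indices $\nu$ with $|\nu|\le L$. For each $i$ we have $\sum_\nu\nu_i=ML/(\rho+1)=2lM$.

The leading forms are a regular sequence, so their ideal contains all forms of degree greater than $\rho(l-1)$. By induction on the degree, the forms of any given degree are spanned by leading forms of products $\y^\kappa\phi^\lambda$ with $|\kappa|\le\rho l$. Choose a basis of this shape in each degree up to $L$. The corresponding products $\y^\kappa\phi^\lambda$ are a basis of the polynomials of degree at most $L$. The sum $\Sigma$ of all their $|\lambda|$ satisfies
\[
\Sigma\ge\sum_\nu(|\nu|-\rho l)/l=\rho M .
\]
The matrix expressing this basis in monomials is block triangular, and its diagonal blocks are integral and involve only the leading forms. So its determinant $\mathcal D$ is an integer with $1\le|\mathcal D|\ll B^\Sigma$.

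We next choose $M$ points of $Z$. Discard the fibres in the last coordinate of density below $\mu/2$, sort the others dyadically by density, and keep the class of largest total mass. Repeat this with the projection of that class to the first $\rho-1$ coordinates, and so on. We obtain numbers $\mu_i$ with $\mu_1\cdots\mu_\rho\gg\mu^{1+\eps}$, a set of $y_1$ of density at least $\mu_1$, for each such $y_1$ a set of $y_2$ of density at least $\mu_2$, and so on, such that all resulting points lie in $Z$. In each set at level $i$ we greedily pick $L+1$ elements whose differences $\Delta$ satisfy
\[
(\Delta,u^\Sigma)\ll u^\eps/\mu_i\quad\text{in case (i)},\qquad|\Delta|\gg\mu_i\quad\text{in case (ii)}.
\]
In case (i) this is possible because the integers $\Delta$ with $(\Delta,u^\Sigma)>X$ have density $O(u^\eps/X)$.

This gives points $\y(\nu)\in Z$ for $|\nu|\le L$, whose $i$th coordinate $y_i(\nu_1,\ldots,\nu_i)$ depends only on $\nu_1,\ldots,\nu_i$. The polynomial
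\[
\prod_{i=1}^\rho\prod_{0\le j<\nu_i}\big(y_i-y_i(\nu_1,\ldots,\nu_{i-1},j)\big)
\]
is $\y^\nu$ plus terms of lower degree, and it vanishes at $\y(\nu')$ if $\nu'$ precedes $\nu$ lexicographically. Hence $V=\det(\y(\nu')^\nu)$ is, up to sign, a product of differences $\Delta$, with $2lM$ factors from each level.

Evaluating our basis at these points gives a matrix of determinant $\pm\mathcal DV$. In case (i) this is divisible by $u^\Sigma$, whence
\[
u^\Sigma\ll B^\Sigma u^\eps(\mu_1\cdots\mu_\rho)^{-2lM}.
\]
In case (ii) it is $O(\delta^\Sigma)$, whence $(\mu_1\cdots\mu_\rho)^{2lM}\ll\delta^\Sigma$. Both claims follow from $\Sigma\ge\rho M$.
\end{proof}

\begin{lemma}\label{W2}
If $P^{1/2}\le Q(\alpha)\le2D$, then $U(\alpha)\ll P^\eps H^{-r}$.
\end{lemma}

\begin{proof}
Write $\alpha=a/q+\gamma P^{-d}$ with $Q(\alpha)=qT$ and $T=1+|\gamma|$. Factor $q=q_1q_2$ into coprime parts, with $q_1$ cube-free and $q_2$ cube-full. We first show that
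\begin{equation}\label{poisson}
U(\alpha)\ll P^\eps\big((q_2T/q_1)^{1/2}+(qT)^{1/2}/P\big)^r .
\end{equation}
Use \eqref{final} with $k=0$ and $\Bbbk=\Q$, and write $a/q=c_1/q_1+c_2/q_2$. By the Cauchy--Schwarz inequality and Parseval's identity, the Fourier coefficients of $e(c_2f/q_2)$ have $\ell^1$-norm at most $q_2^{r/2}$. On the support of $W$ we have $e(\gamma P^{-d}f(\y))=V(\y/P)$, where $V$ has bounded support and $\partial^\kappa V\ll T^{|\kappa|}$. In the same way,
\[
\int|\widehat V(\zeta)|\d\zeta\ll T^{r/2}\Big(\int(1+|\zeta|/T)^{2r}|\widehat V(\zeta)|^2\d\zeta\Big)^{1/2}\ll T^{r/2}.
\]
By \eqref{periodic} it remains to show that the Fourier coefficients of $e(c_1f/q_1)$ are $O(q_1^{-r/2+\eps})$. They factor over the prime powers $p^j\,\|\,q_1$. The leading form of $f$ is fixed, so its bad primes cost $O(1)$. For the other primes we use Deligne's bound if $j=1$. If $j=2$, substituting $\y+p\z$ for $\y$ bounds the factor by $p^{-r}$ times the size of a fibre of $\nabla f$ modulo $p$. By B\'ezout's theorem that size is at most $(d-1)^r$. This proves \eqref{poisson}.

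The lemma follows from \eqref{poisson} unless $q_1<\frac12q_2TP^{2\eta}$. In that case our bounds on $Q(\alpha)=q_1q_2T$ give
\[
q_1<P,\qquad q_2T\ge P^{1/5}.
\]
We now take $k=5$. As $d$ is large, $\Pi\le P^{1/(1000d)}$. Any integer up to $P^2$ without prime factors above $P^{2/3}$ is a product of five integers up to $P^{2/3}$, and so is admissible. To see this, merge two factors as long as their product is at most $P^{2/3}$; six remaining factors would have product greater than $P^2$. There are three cases.

\emph{Case 1: the largest prime factor $p$ of $q$ exceeds $P^{1/30}$.} A prime factor of $q$ above $P^{2/3}$ cannot divide $q_2$, since $q\le P^2$. As $q_1<P$, it follows that $p<P$ and that $m=q/p$ has no prime factor above $P^{2/3}$. Also $|\alpha m-a/p|\le P^{2-d}$. So Lemma \ref{prime} applies.

In the other two cases $q$ has no prime factor above $P^{1/30}$. We take $\Bbbk=\Q$ and show that the sum in \eqref{final} is $O(P^{\eps-\rho/(90d)})$. This is $O(P^\eps H_5^{-\rho})$, so that Lemma \ref{vdc} completes the proof.

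\emph{Case 2: $q_2\ge P^{1/10}$.} The largest square dividing $q_2$ is at least $q_2^{2/3}$. Hence there is an integer $u\in[P^{1/30},P^{1/15}]$ with $u^2\mid q$. Take $m=q/u^2$. Then $\alpha m$ may be replaced by $a/u^2$ in \eqref{final}. On a progression $\y=\y_0+u\z$ the phase is linear in $\z$ modulo $1$, with frequency $a\nabla f(\y_0)/u$. By \eqref{linear} at scale $P/u$, the progression contributes $O(P^{-N})$ unless $\nabla f(\y_0)\equiv0\bmod u$. By Lemma \ref{sub}(i), the remaining progressions contribute $O(P^\eps(\Pi/u)^{\rho/(2d)})$, which is enough.

\emph{Case 3: $T\ge P^{1/10}$.} Start from $m=q=m_1\cdots m_5$ and double the $m_i$ one at a time, keeping $m_i\le P^{199/200}$. The quantity $\Lambda=|\gamma|mP^{-5}$ starts below $1$ and ends $\gg P^{3/40}$. So there is an admissible multiple $m$ of $q$ with $\Lambda\asymp P^{1/15}$. Put $\tilde f(\bft)=P^{5-d}f(P\bft)$. This has the same leading form as $f$, and its derivatives are $O(\Pi)$ for $|\bft|\ll1$ by \eqref{deriv}. Since $\Lambda\Pi\le P^{1/2}$, Poisson summation turns the sum in \eqref{final} into
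\[
\int W(P\bft)e(\pm\Lambda\tilde f(\bft))\d\bft+O(P^{-N}).
\]
Insert a smooth partition of unity at scale $(\Lambda\Pi)^{-1/2}$, and put $\delta=\Lambda^{-1/3}$. Suppose that a piece contains a point with $|\nabla\tilde f|>\delta$. We expand $\tilde f$ about that point and absorb the terms of degree at least two into the weight. As $\Lambda\delta(\Lambda\Pi)^{-1/2}\gg P^{1/100}$, the piece contributes $O(P^{-N})$. By Lemma \ref{sub}(ii), all other pieces together contribute $O(P^\eps\delta^{\rho/(2d)})$, which is again enough.
\end{proof}

For the second range we need products of short factors in prescribed residue classes. We quote two results.
\begin{itemize}
\item[(A)] There is an absolute constant $C_1$ such that, for $y$ large, $y\le q\le y^{13/2}$ and $(c,q)=1$, some $m\le q^{C_1}$ with $m\equiv c\bmod q$ has no prime factor above $y$. This follows from Harper's equidistribution theorem \cite[Theorem 1]{Har}, since $13/2<4\sqrt e$.
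\item[(B)] For every character $\chi$ modulo $q$ one has $L(\frac12+it,\chi)\ll(q(1+|t|))^{3/16+\eps}$. This is due to Heath-Brown \cite{HB80}.
\end{itemize}

\begin{lemma}\label{short}
Let $q\le D$, $(c,q)=1$ and $M_1,\ldots,M_{40}\ge P^{7/8}$. Then there are integers $m_i\asymp M_i$ with $\prod m_i\equiv c\bmod q$ and $|\log\prod(m_i/M_i)|\le q/D$.
\end{lemma}

\begin{proof}
Put $\Delta=q/D$. Let $\psi$ be smooth and even, positive on $(-1,1)$ and zero elsewhere. We need the positivity of
\[
\mathcal N=\sum_{m_1\cdots m_{40}\equiv c\bmod q}\psi\Big(\frac1\Delta\log\prod_i\frac{m_i}{M_i}\Big)\prod_i\frac{\psi(\log(m_i/M_i))}{m_i}.
\]
By orthogonality and Fourier inversion,
\[
\mathcal N=\frac\Delta{\varphi(q)}\sum_{\chi\bmod q}\overline\chi(c)\int_\R\widehat\psi(\Delta t)\prod_iA_i(\chi,t)\d t,
\]
where $A_i(\chi,t)=\sum_m\chi(m)m^{-1}\psi(\log(m/M_i))e(t\log(m/M_i))$. We apply Mellin inversion to $A_i$, move to the critical line and use (B). Since $q(1+|t|)\le P^2(1+\Delta|t|)$ and $M_i^{-1/2}\le P^{-7/16}$, this gives
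\[
A_i(\chi,t)=\mathbf 1_{\chi=\chi_0}\frac{\varphi(q)}q\widehat\psi(t)+O\big(P^{-1/16+\eps}(1+\Delta|t|)\big).
\]
We multiply out. Every term except the product of the forty errors has $\chi=\chi_0$ and contains a factor $\widehat\psi(t)$. Therefore
\[
\mathcal N=\frac\Delta{\varphi(q)}\Big(\Big(\frac{\varphi(q)}q\Big)^{40}\int_\R\widehat\psi(\Delta t)\widehat\psi(t)^{40}\d t+O(P^{-1/16+\eps})\Big)+O(P^{-5/2+\eps}).
\]
The integral equals $\int\psi(v)\psi^{*40}(\Delta v)\d v\gg1$. As $\varphi(q)/q\gg P^{-\eps}$ and $\Delta/\varphi(q)\ge P^{-2}$, we get $\mathcal N>0$.
\end{proof}

\begin{lemma}\label{W3}
If $Q(\alpha)>2D$, then $U(\alpha)\ll H^{-r}$.
\end{lemma}

\begin{proof}
Take $k=d-2$, so that $H_k=P^{1/2}$ and $\Pi=D/P$. Note that $H_i\le P^{1/100}$ for $i\le d-8$. By Lemma \ref{prime} it suffices to find an admissible $m$, a prime $p\in[P,2P]$ and an integer $b$ with
\begin{equation}\label{target}
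|\alpha mp-b|\ll1/D,\qquad p\nmid b .
\end{equation}
Fix an integer $L\ge7C_1+40$, and let $d_0\ge4L+8$. Choose coprime $a,q$ with $q\le P^L$ and $\theta=q\alpha-a$ of size at most $P^{-L}$. Since $U$ and $Q$ are even, we may assume $\theta\ge0$. Let $p\in[P,2P]$ be any prime not dividing $q$.

\emph{Case 1: $q>P^{6.2}$.} Let $n_1$ and $n_2$ each run over the products of $2L$ integers from $[1,q^{1/(2L)}]$, counted with multiplicity. There are $\asymp q$ such products, the multiplicities are $O(P^\eps)$, and $m=n_1n_2$ is admissible. As $t$ runs over an interval of length $q/2$, the points $\alpha t$ are $1/(2q)$-spaced modulo $1$. So the Cauchy--Schwarz inequality and the large sieve give, for $X\le q$,
\[
\sum_{h\le X}\Big|\sum_{n_1,n_2}e(h\alpha n_1n_2)\Big|\ll P^\eps\sum_{t\le Xq}\Big|\sum_{n_2}e(\alpha tn_2)\Big|\ll P^\eps Xq^{3/2}.
\]
By the Erd\H os--Tur\'an inequality the points $\alpha n_1n_2$ have discrepancy $O(P^\eps q^{-1/2})=o(P^{-3})$. Hence $\|\alpha m-1/p\|\le P^{-3}$ for some $m$, which implies \eqref{target}.

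In the other two cases we arrange that $amp\equiv-1\bmod q$, and put $b=(amp+1)/q$. Then $p\nmid b$ and
\begin{equation}\label{identity}
\alpha mp-b=(\theta mp-1)/q .
\end{equation}

\emph{Case 2: $D<q\le P^{6.2}$.} By (A) with $y=P^{0.99}$, the congruence has a solution $m\le P^{L-2}$ with no prime factor above $y$. Merging factors as before, we write $m$ as a product of at most $3L$ integers up to $y$. So $m$ is admissible. As $\theta mp\le1$, \eqref{target} follows from \eqref{identity}.

\emph{Case 3: $q\le D$.} Now $Q(\alpha)>2D$ forces $\theta>DP^{-d}$. Hence $X=1/(\theta p)$ satisfies
\[
P^{35}\le X\le P^{d-1}/D=\prod_{i\le k}P/H_i .
\]
Start with $m_i=1$ for all $i>40$, and put $X'=X/\prod_{i>40}m_i$. Replace these $m_i$ one at a time by primes in $[P/H_i,2P/H_i]$ not dividing $q$, until $X'\le\prod_{i\le40}P/H_i$. The last product is at least $P^{39}$, so we still have $X'\ge P^{35}$. Thus $X'=M_1\cdots M_{40}$ with $P^{7/8}\le M_i\le P/H_i$. Lemma \ref{short} supplies $m_1,\ldots,m_{40}$ such that $m$ is admissible, solves the congruence, and has $\theta mp=m/X=1+O(q/D)$. Again \eqref{target} follows from \eqref{identity}.
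\end{proof}

Lemmas \ref{W1}, \ref{W2} and \ref{W3} show that in every degree $d\ge2$,
\begin{equation}\label{pointwise}
U(\alpha)\ll P^\eps\min(P,Q(\alpha))^{-r/w}\qquad\text{if }Q(\alpha)\ge P^{1/2}.
\end{equation}

\section{Minor arc estimates}
From now on $d\ge2$ is arbitrary. For most $\alpha$ a suitable multiplier exists after fewer differencing steps. We show this by a variance calculation of the kind used in metric Diophantine approximation.

\begin{lemma}\label{level}
Uniformly for $0\le\lambda\le1/2$, one has $U(\alpha)\ll P^{-\lambda r}$ for all $\alpha\in[0,1]$ outside a set of measure $O(P^{-d+(2^{d+1}-4)\lambda+\eps})$.
\end{lemma}

\begin{proof}
Let $H=P^\lambda$, and let $k\in[0,d-2]$ be the largest integer with $2^{k+1}\lambda\le1$. Put
\[
R=P^2/H_k^2,\qquad M=P^k/\Pi,\qquad\delta=\tfrac14RP^{k-d}/\Pi .
\]
Then $R\ge P\ge H_k^2$ and $\delta\le1/4$. Let $\mathbf 1_\delta(t)$ be the indicator function of $\|t\|\le\delta$, and set
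\[
Z(\alpha)=\sum_{R\le p\le2R}\ \sum_{P/H_i\le m_i\le2P/H_i}\big(\mathbf 1_\delta(\alpha mp)-\mathbf 1_{\delta/p}(\alpha m)\big),\qquad m=m_1\cdots m_k .
\]
This counts solutions of $|\alpha mp-b|\le\delta$ with $p\nmid b$. So $U(\alpha)\ll H^{-r}$ whenever $Z(\alpha)\ne0$, by Lemma \ref{prime}. The mean of $Z$ over $[0,1]$ is $\gg\delta MR/\log P$.

The $h$th Fourier coefficient of $\mathbf 1_\delta$ is $O(\min(\delta,1/|h|))$. Hence for integers $u,v\asymp X$ the covariance of $\mathbf 1_\delta(\alpha u)$ and $\mathbf 1_\delta(\alpha v)$ is
\[
\ll\sum_{t\ge1}\min\Big(\delta,\frac{(u,v)}{tX}\Big)^2\ll\frac{\delta\,(u,v)}X .
\]
The sum of these bounds over $u,v$ is $O(\delta X^{1+\eps})$. By the divisor bound, the terms $\mathbf 1_\delta(\alpha mp)$ of $Z$ have a sum of variance $O(P^\eps\delta MR)$. For each $p$ the terms $\mathbf 1_{\delta/p}(\alpha m)$ have a sum of variance $O(P^\eps\delta M/R)$. By the triangle inequality in $L^2$, the variance of $Z$ is $O(P^\eps\delta MR)$. Chebyshev's inequality now gives
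\[
\meas\{Z=0\}\ll\frac{P^\eps}{\delta MR}\ll P^{-d+2l-4+(2^{k+3}-4)\lambda+\eps},\qquad l=d-k .
\]
For $l=2$ this is the claim. For $l\ge3$ we have $2^{k+2}\lambda>1$, and so $(2^{d+1}-2^{k+3})\lambda\ge2^{l-1}-2\ge2l-4$.
\end{proof}

Fix a small $\nu>0$ and put $Y=P^{1-\nu}$. The major arcs $\mathfrak M$ consist of the $\alpha\in\R/\Z$ with $Q(\alpha)\le Y$, and $\mathfrak m$ is their complement.

\begin{lemma}\label{minor}
If $\Theta>0$, then $\int_{\mathfrak m}|S(\alpha)|\d\alpha\ll P^{s-d+\eps}Y^{-\Theta}$.
\end{lemma}

\begin{proof}
By \eqref{box} it is enough to integrate $U$. The set on which $U(\alpha)\ll P^{-r/2}$ contributes $O(P^{-d-\Theta})$, because $w\ge2$ and $2^{d+1}-4\ge2d$. We split the rest of $\mathfrak m$ dyadically according to the size $CP^{-\lambda r}$ of $U$, where $C$ is a large constant. By Lemma \ref{level} each part contributes $O(P^{-d-\lambda w\Theta+\eps})$. By \eqref{pointwise} only those $\lambda$ with $P^{\lambda w}\gg YP^{-\eps}$ occur.
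\end{proof}

\section{Major arc analysis}
The set $\mathfrak M$ is the union of the arcs $\alpha=a/q+\gamma P^{-d}$ with $(a,q)=1$ and $qT\le Y$, where from now on $T=1+|\gamma|$. These arcs are disjoint, since $2Y^2<P^d$. The next lemma is \cite[Lemma 5.1]{Sch}, with the error expressed in terms of $qT$.

\begin{lemma}\label{EM}
On each major arc, and for each fixed $N\ge1$,
\[
S(\alpha)=\sum_{|\iota|<N}(P/q)^{s-|\iota|}S_\iota(P;a,q)J_\iota(\gamma)+O\big(P^s(qT/P)^N\big).
\]
\end{lemma}

\begin{proof}
For a smooth function $G$ of one variable, the Euler--Maclaurin formula reads
\begin{align*}
\frac qP\sum_{\substack{Pa_i<x\le Pb_i\\x\equiv z\bmod q}}G\Big(\frac xP\Big)
={}&\int_{a_i}^{b_i}G(t)\d t-\frac{(-q/P)^N}{N!}\int_{a_i}^{b_i}\beta_N\Big(\frac{Pt-z}q\Big)G^{(N)}(t)\d t\\
&+\sum_{j=1}^N\frac{(-q/P)^j}{j!}\Big[\beta_j\Big(\frac{Pt-z}q\Big)G^{(j-1)}(t)\Big]_{t=a_i}^{t=b_i}.
\end{align*}
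We split $S(\alpha)$ into classes $\z$ modulo $q$ and apply this in each coordinate to $e(\gamma F)$. A term carrying the factor $(q/P)^j$ involves at most $j$ derivatives, so it is $O((qT/P)^j)$. After multiplying by $(P/q)^se(aF(\z)/q)$ and summing over $\z$, the terms with $j<N$ give the stated sum, with $j=|\iota|$. The others give the error.
\end{proof}

\section{Singular series and singular integral}
We define
\begin{gather*}
S(a,q;\bfv)=\sum_{\z\bmod q}e\Big(\frac{aF(\z)+\bfv\cdot\z}q\Big),\\
I(\gamma,\zeta)=\int_{\R^s}\omega(\x)e(\gamma F(\x)-\zeta\cdot\x)\d\x .
\end{gather*}
By non-stationary phase there is a constant $C_0\ge1$ with
\begin{equation}\label{tail}
I(\gamma,\zeta)\ll|\zeta|^{-N}\qquad\text{for }|\zeta|\ge C_0T .
\end{equation}

\begin{lemma}\label{local}
Let $(a,q)=1$. Uniformly in $\bfv$, $\zeta$ and $P$, one has
\begin{align*}
S(a,q;\bfv)&\ll q^{s-r/w+\eps},&S_\iota(P;a,q)&\ll_\iota q^{s-r/w+\eps},\\
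I(\gamma,\zeta)&\ll T^{-r/w+\eps},&J_\iota(\gamma)&\ll_\iota T^{|\iota|-r/w+\eps}.
\end{align*}
\end{lemma}

\begin{proof}
Apply \eqref{box} and \eqref{pointwise} with $q$ in place of $P$, for which $Q(a/q)=q$. This gives the first bound, and the same bound for sums over any box inside $[0,q)^s$. The second follows by partial summation, as each Bernoulli factor has variation $O(1)$ on $[0,q)$.

For the third bound we may assume $|\zeta|\le C_0T$. Take $P=2C_0T$ and $\alpha=\gamma P^{-d}$. For $q\le T$ we have $\|q\alpha\|=q|\alpha|$, so $Q(\alpha)=T$. By Poisson summation,
\[
P^{-s}\sum_\x\omega(\x/P)e(\alpha F(\x)-\zeta\cdot\x/P)=\sum_{\bfv\in\Z^s}I(\gamma,\zeta+P\bfv).
\]
The left side is $O(T^{-r/w+\eps})$ by \eqref{pointwise}, and the terms $\bfv\ne0$ contribute $O(T^{-N})$ by \eqref{tail}.

Finally $e(\gamma F(\x))=\int I(\gamma,\zeta)e(\zeta\cdot\x)\d\zeta$ near $\overline\B$. Differentiating and integrating over the face, we find
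\[
J_\iota(\gamma)\ll\int|I(\gamma,\zeta)|\prod_{i\in I_1\cup I_2}(1+|\zeta_i|)^{\tau_i}\prod_{i\in I_3}(1+|\zeta_i|)^{-1}\d\zeta .
\]
The fourth bound now follows from the third and \eqref{tail}.
\end{proof}

In particular, $\grS_\iota$ and $\J_\iota$ converge absolutely and are bounded whenever $|\iota|<r/w-2$.

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
We have $R_\B(P,n)=\int_0^1S(\alpha)e(-\alpha n)\d\alpha$. On $\mathfrak M$ we use Lemma \ref{EM} with $N\ge(d+K)/\nu$. Its error term contributes $O(P^{s-d-K})$. An index $\iota$ with $|\iota|=j$ contributes
\[
P^{s-d-j}\sum_{q,a}\int_{qT\le Y}q^{j-s}S_\iota(P;a,q)e(-an/q)J_\iota(\gamma)e(-\gamma P^{-d}n)\d\gamma .
\]
By Lemma \ref{local} the integrand is $O((qT)^{j-r/w+\eps})$. The triples $(q,a,\gamma)$ with $qT\le X$ have total measure at most $2X^2$. So the range $qT\asymp X$ contributes $O(P^{s-d-j}X^{j+2-r/w+\eps})$.

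If $j<r/w-2$, we remove the condition $qT\le Y$ and obtain the term $\grS_\iota\J_\iota P^{s-d-j}$. If $j\ge r/w-2$, we discard the whole contribution. In both cases the error is
\[
\ll P^{s-d-j}Y^{j+2-r/w+\eps}\le P^{s-d+\eps}Y^{2-r/w}.
\]
Since $2w\le2^{d+1}-4$, we have $r/w-2\ge\Theta>K-1$. Hence all terms with $j<K$ are retained, and the retained terms with $j\ge K$ are $O(P^{s-d-K})$. Together with Lemma \ref{minor} this gives the expansion with error $O(P^{s-d-K}+P^{s-d+\eps}Y^{-\Theta})$. It remains to take $\nu$ small in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
For $1\le q'\le q/2$ we have $\|q'\alpha\|\ge1/(2q)$, and so $Q(\alpha)\ge\frac12\min(q,P^d/q)$. By \eqref{box} it is thus enough to extend \eqref{pointwise} to $Q(\alpha)<P^{1/2}$. Changing notation, write $\alpha=a/q+\gamma P^{-d}$ with $Q(\alpha)=qT$. Poisson summation gives
\[
U(\alpha)\le\sup_\xi\sum_{\bfv\in\Z^s}q^{-s}|S(a,q;\bfv)|\,|I(\gamma,P(\bfv/q-\xi))| .
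\]
The points $P(\bfv/q-\xi)$ are at least $T$ apart. So Lemma \ref{local} and \eqref{tail} give $U(\alpha)\ll(qT)^{-r/w+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rat}]
No $P/m$ is an integer, so M\"obius inversion gives
\[
N_X(P)=\frac12\sum_{m\le P}\mu(m)\big(R_\B(P/m,0)-1\big).
\]
We insert Theorem \ref{main}. As $s-d-\Theta\ge s/2>2$, the errors have a sum of the required size. The terms $-1$ and the completion of the sums over $m$ cost $O(P)$.
\end{proof}

\section{Limits of the expansion}

\begin{proof}[Proof of Theorem \ref{sharp}]
(i) For $E\subset\{1,\ldots,K-1\}$ define a box $\B_E$ as follows. For $i<K$ the variable $x_i$ lies in $(0,1]$ if $i\in E$, and in $(-1,0]$ if not. All other variables lie in $(-1,1]$.

First take $E=\{1,\ldots,K-1\}$ and $\iota=(\emptyset,I_2,0)$, where $I_2$ indexes $x_1,\ldots,x_{K-1}$. Summing over the $y_i$ gives $S_\iota(P;a,q)=(-1/2)^{K-1}q^{K+1}$. So $\grS_\iota(P,0)$ is the divergent series $(-1/2)^{K-1}\sum_q\varphi(q)q^{-2}$.

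Next let $P\notin\Z$, and consider $\sum_E(-1)^{|E|}R_{\B_E}(P,0)$. This counts the zeros of $F$ in $(-P,P)^s$ with the weight $\prod_{i<K}(\mathbf 1_{x_i=0}-\operatorname{sgn}x_i)$. The form is invariant under each map $(x_i,y_i)\mapsto(-x_i,-y_i)$, so the terms containing a sign cancel. What remains is
\[
(2\lfloor P\rfloor+1)^{K-1}\,\#\{\z\in\Z^4:|\z|<P,\ z_1z_2+z_3z_4=0\}\gg P^{K+1}\log P .
\]
For the last step count the vectors $(ug,vh,uh,-vg)$ with $(g,h)=1$.

Now let $|\iota|<K-1$. The corresponding term converges by Theorem \ref{main}. For some $i<K$ both $x_i$ and $y_i$ belong to $I_3$. By the same symmetry, $\grS_\iota\J_\iota$ does not depend on whether $i\in E$. So these terms cancel in the alternating sum over $E$. As $s-2-(K-1)=K+1$, one of the boxes $\B_E$ has the stated property.

(ii) Take $\iota=(\emptyset,\{1\},(j-1,0,\ldots,0))$ and $q=p^d$, where $p>d$ is a prime with $p\equiv-1\bmod d$. Then $\sum_{z\bmod q}e(az^d/q)=q/p$ for $p\nmid a$, see \cite[Lemma 4.4]{Vau}. Summing over $a$, we find that the $q$th term of $\grS_\iota(P,1)$ is
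\[
-\frac{q^jp^{1-s}}{j!}\sum_{z\bmod q}\Big(\mathbf 1_{z^d\equiv1\bmod q}-\frac1p\mathbf 1_{z^d\equiv1\bmod q/p}\Big)\beta_j(-z/q).
\]
Modulo a power of $p$, the only $d$th roots of unity are $1$ and, for even $d$, also $-1$. So the first indicator contributes $(d,2)B_j(0)+o(1)$ as $p\to\infty$. The second contributes $O(p^{-j})$, by the identity $\sum_{t\bmod p}\beta_j(x+t/p)=p^{1-j}\beta_j(px)$. As $j$ is even, $B_j(0)\ne0$. Hence the term has size $\asymp p^{dj+1-s}$ and does not tend to zero.
\end{proof}

\end{document}
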